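\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def \l {\lambda}
\def \eps {\varepsilon}
\def \cE {\mathcal{E}}
\def \leq {\leqslant}
\def \geq {\geqslant}

\title{Decompositions of complete multigraphs into arbitrary graphs of small maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
Wilson showed that divisibility conditions govern when a large complete graph decomposes into copies of one fixed graph. Cameron and Horsley showed that deciding whether a complete multigraph decomposes into a given list of stars is $\mathsf{NP}$-complete. We characterise, for large $n$, when $\lambda K_n$ decomposes into an arbitrary list of graphs of maximum degree $\Delta \leq c\log n/\log\log n$. The graphs may have any orders up to $n$ and any degree sequences. A decomposition exists precisely when the degrees can be made to add up correctly at every vertex while the edges among $\Delta^{O(\Delta)}$ explicitly given vertices are packed. The bound on $\Delta$ is best possible up to a factor of order $\log\log n$. It follows that the problem can be decided in polynomial time for every fixed $\Delta$, and in particular for cliques of specified bounded orders.
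\end{abstract}

\section{Introduction}

We write $\l K_n$ for the multigraph on $n$ vertices with exactly $\l$ edges between every two vertices, and $\l K_V$ when its vertex set is $V$. Given simple graphs $H_1,\ldots,H_t$, a \emph{decomposition of $\l K_n$ into $H_1,\ldots,H_t$} is a partition of its edges into $t$ parts, the $i$th of which forms a copy of $H_i$. We call $H_1,\ldots,H_t$ the \emph{guests}. We take them to be vertex-disjoint and to have at least one edge each, and we add isolated vertices so that each has exactly $n$ vertices. Logarithms are natural.

Necessary and sufficient conditions for such a decomposition are known when the guests are all matchings \cite{Bar}, all paths \cite{Bry} or all cycles \cite{BHMS}. For stars, Cameron and Horsley \cite{CH} proved that the problem is $\mathsf{NP}$-complete for each $\l \geq 2$. They suggested that it is low maximum degree that can make problems of this kind tractable, and they asked what happens for cliques of specified orders. In this paper we solve the problem, for large $n$, for all lists of guests of low maximum degree.

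Earlier general results are of three kinds. The first concerns guests of bounded order. It includes Wilson's theorem \cite{Wil}, its extension by Caro and Yuster \cite{CY} to certain lists, and the work of Keevash \cite{Kee2}. The second concerns approximate decompositions, which leave a small proportion of the edges uncovered. These were found for guests of bounded degree by Kim, K\"uhn, Osthus and Tyomkyn \cite{KKOT}, and for guests of bounded degeneracy and maximum degree $o(n/\log n)$ by Allen, B\"ottcher, Hladk\'y and Piguet \cite{ABHP}. The third gives exact decompositions into large guests when many of them have a special form, such as trees \cite{JKKO}, graphs with many leaves \cite{ABCT}, or $2$-factors \cite{GJKKO,KS}.

We consider the following decision problem for each pair of positive integers $\l$ and $\Delta$.

\begin{description}[itemsep=0mm,parsep=0mm,topsep=1mm]
\item[\textmd{\textsc{$(\l,\Delta)$-graph decomp}}]
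\item[\textit{\textmd{Instance:}}] An integer $n$ and graphs $H_1,\ldots,H_t$, each of order at most $n$ and maximum degree at most $\Delta$, with $\l\binom n2$ edges in total.
\item[\textit{\textmd{Question:}}] Is there a decomposition of $\l K_n$ into $H_1,\ldots,H_t$?
\end{description}

\begin{theorem}\label{T:alg}
For all fixed $\l$ and $\Delta$, \textsc{$(\l,\Delta)$-graph decomp} can be solved in polynomial time.
\end{theorem}

This includes cliques of specified bounded orders. It matters that the multigraph being decomposed is complete, since it is $\mathsf{NP}$-complete to decide whether an arbitrary graph decomposes into triangles (see \cite{DT}).

Theorem~\ref{T:alg} follows from a characterisation, which is our main result. Fix a set $V$ of $n$ \emph{positions}. A \emph{placement} is a map to $V$ that restricts to a bijection on the vertex set of each guest. It is \emph{balanced} if, for each position, the degrees of the vertices placed there sum to $\l(n-1)$. This is a condition on degree sequences alone. A map \emph{packs} a set $P$ of vertices if it sends at most $\l$ of the edges with both ends in $P$ to each pair of positions. So a decomposition is a balanced placement that packs the set of all vertices.

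Let $\mu_i$ be a most frequent degree in $H_i$. The \emph{excess} of a vertex of $H_i$ is its degree minus $\mu_i$. In Section~\ref{S:balanced} we define a set $\cE$ of \emph{exceptional} vertices, which can be computed from the degrees in polynomial time. It has at most $\Delta^{315\Delta}$ elements, and each of them has a nonzero excess that is shared by at most $\Delta^{35\Delta}n$ vertices in the whole list.

\begin{theorem}\label{T:main}
There is an absolute constant $c>0$ such that the following holds for each $\l$ and all sufficiently large $n$. Let $2 \leq \Delta \leq c\log n/\log\log n$ and let $H_1,\ldots,H_t$ be guests of maximum degree at most $\Delta$. There is a decomposition of $\l K_n$ into $H_1,\ldots,H_t$ if and only if some balanced placement packs $\cE$.
\end{theorem}

The next result shows that the exceptional set cannot be dropped, and that the bound on $\Delta$ cannot be raised by more than a factor of order $\log\log n$.

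\begin{theorem}\label{T:sharp}
Let $\l=1$.
\begin{itemize}[itemsep=0mm]
\item[\textup{(a)}] For infinitely many $n$, some list of guests of maximum degree at most $5$ has a balanced placement but does not decompose $K_n$.
\item[\textup{(b)}] For infinitely many $n$, some list of $d$-regular guests with $d \leq 3\log n$ and $\binom n2$ edges in total does not decompose $K_n$.
\item[\textup{(c)}] For each $\alpha>0$, the decision problem is $\mathsf{NP}$-complete if $\Delta$ is replaced by $n^\alpha$.
\end{itemize}
\end{theorem}

Often $\cE$ is empty. For example, if the guests are regular and their degrees sum to $\l(n-1)$, then every excess is $0$ and every placement is balanced. So Theorem~\ref{T:main} contains the statement conjectured by Glock, Joos, Kim, K\"uhn and Osthus \cite{GJKKO} for regular guests of bounded degree, and extends it almost to the degree at which it becomes false. It also has the following consequence.

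\begin{corollary}\label{C:wilson}
In the setting of Theorem~\ref{T:main}, suppose each guest has at most $n/(10\Delta)$ non-isolated vertices, and each positive degree that occurs in the list occurs more than $\Delta^{35\Delta}n$ times. Then a decomposition exists if and only if the guests have $\l\binom n2$ edges in total and the greatest common divisor of their degrees divides $\l(n-1)$.
\end{corollary}

The hypotheses hold for copies of a single graph $H$ with the right total number of edges once $n \geq \Delta^{36\Delta}|V(H)|$. So for graphs $H$ of bounded degree, the threshold in Wilson's theorem is linear in the order of $H$.

\section{Theorem~\ref{T:main} proof strategy}\label{S:strategy}

Only the sufficiency in Theorem~\ref{T:main} needs proof. In Section~\ref{S:balanced} we use exchanges to pack all vertices whose excess is rare. What remains of the balance condition is a quota, for each position, on the number of vertices of each excess. In Section~\ref{S:approx} we prove an approximate decomposition lemma for spanning graphs of growing degree. In Section~\ref{S:switch} we build an absorber which can cover any multigraph with the correct degrees on a small set of positions. It works only by permuting distant vertices of equal degree, so it can be built from arbitrary guests. In Section~\ref{S:proof} we combine these. There we hold back a few vertices, and use them to meet the quotas and to confine the uncovered edges to the small set.

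Several ideas come from earlier work. Confining the uncovered edges to a small set is the approach of Barber, K\"uhn, Lo and Osthus \cite{BKLO}. Building an absorber from integer combinations of small configurations follows Keevash (see \cite{KeeShort}), and we also use the robustly matchable graphs of Montgomery \cite{Mon}. The exchanges in Section~\ref{S:balanced} extend those of Sauer and Spencer \cite{SS}. Embedding by successive perfect matchings is used in \cite{KKOT}, and the reweighting in Section~\ref{S:approx} is adapted from the online matching algorithm of Blikstad, Svensson, Vintan and Wajc \cite{BSVW}.

From now on $\l$ is fixed, $n$ is large and $L=\log n$. The bound on $\Delta$ gives $\Delta=o(L)$ and $L^\Delta \leq n^c$. We use a constant $B \geq 5$, specified in Section~\ref{S:proof}, and take $c$ to be small in terms of $B$. Implicit constants depend only on $\l$. We write $x=y\pm z$ for $|x-y| \leq z$.

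We end this section with two probabilistic tools. The first is immediate from Freedman's inequality \cite{Fre}. We often apply it to independent variables without comment.

\begin{lemma}\label{L:freedman}
Let $X_j \in [0,s]$ be determined by the first $j$ steps of a finite random process, and let $m_j$ be its mean conditional on the first $j-1$ steps. Suppose that always $\sum m_j \leq M$. With probability at least $1-e^{-L^3}$, every partial sum of $\sum(X_j-m_j)$ has absolute value at most $L^2\sqrt{sM}+L^4s$.
\end{lemma}

\begin{lemma}\label{L:match}
Let a set of items be partitioned into groups of size at least $2$, and give each group $X$ a multiset $U_X$ of $|X|$ positions. For $z \in X$, let $p(z,u)$ be the proportion of elements of $U_X$ equal to $u$. Suppose that some pairs of items conflict, some positions are forbidden for some items, and
\begin{itemize}[itemsep=0mm]
\item[\textup{(a)}] for each item $z$ and position $u$, the sum of $p(z',u)$ over the items $z'$ conflicting with $z$ is at most $\frac1{100}$;
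\item[\textup{(b)}] for each group $X$, at most $\frac1{100}|X|$ elements of $U_X$ are forbidden for any item of $X$, and any position is forbidden for at most $\frac1{100}|X|$ items of $X$.
\end{itemize}
Then each group $X$ can be mapped bijectively to $U_X$ so that no item receives a forbidden position and conflicting items receive different positions.
\end{lemma}

\begin{proof}
Regard the elements of the multisets as distinct \emph{places}, and choose independent uniformly random bijections. A bad event says that a given item goes to a given forbidden place, or that two given conflicting items go to two given places with the same position. By (a) and (b), the bad events involving any one item or any one place have total probability at most $\frac3{100}$. So those sharing an item or place with a given bad event have total probability less than $\frac14$. The lopsided Lov\'asz local lemma holds for independent random bijections with this notion of dependence (see \cite{ES,HS}). It shows that all bad events can be avoided.
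\end{proof}

\section{Balanced placements}\label{S:balanced}

For each nonzero integer $\delta \in [-\Delta,\Delta]$, let $nK_\delta$ be the total number of vertices of excess $\delta$. Given a placement, let $c_\delta(v)$ be the number of these at position $v$, and let $\mathbf{c}(v) \in \mathbb{Z}^{2\Delta}$ be the vector of these numbers. Each guest has at least $n/(\Delta+1)$ vertices of excess $0$.

Let $a$ and $b$ be positions in a balanced placement. For each guest, subtract its degree at $b$ from its degree at $a$. These differences lie in $[-\Delta,\Delta]$ and sum to $0$. Any such sequence can be ordered so that its partial sums lie in $(-\Delta,\Delta]$. Hence the guests can be partitioned into sets of size at most $2\Delta$, on each of which the differences sum to $0$. We call these sets \emph{$ab$-teams}. To \emph{flip} a team is to interchange the vertices at $a$ and $b$ in each of its guests. This keeps the placement balanced.

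\begin{lemma}\label{L:rebalance}
Let $\phi$ be a balanced placement and let $P$ be a set of vertices.
\begin{itemize}[itemsep=0mm]
\item[\textup{(a)}] If each position has at most $k$ vertices of $P$, where $k \geq 1$, then some balanced placement agrees with $\phi$ on $P$ and has $c_\delta(v)=K_\delta \pm 16\Delta^2k$ for all $\delta$ and $v$.
\item[\textup{(b)}] If $\phi$ packs $P$ and $|P|<n$, then some balanced placement packs $P$ and has $c_\delta(v)=K_\delta \pm 16\Delta^2$ for all $\delta$ and $v$.
\end{itemize}
\end{lemma}

\begin{proof}
Each $ab$-team $T$ contributes to $\mathbf{c}(a)-\mathbf{c}(b)$ a vector $y_T$ of Euclidean norm at most $4\Delta$. Flipping $T$ negates $y_T$ and preserves $\mathbf{c}(a)+\mathbf{c}(b)$. For any set of teams, a vertex of the polytope defined by $\sum x_Ty_T=0$ and $-1 \leq x_T \leq 1$ has at most $2\Delta$ coordinates outside $\{-1,1\}$. Rounding these gives signs for which $\|\sum \pm y_T\| \leq 8\Delta^2$.

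For (a), minimise $\sum_v\|\mathbf{c}(v)\|^2$ over the balanced placements that agree with $\phi$ on $P$. For any $a$ and $b$, all but at most $2k$ of the $ab$-teams may be flipped. So minimality gives $\|\mathbf{c}(a)-\mathbf{c}(b)\| \leq 8\Delta^2+8\Delta k$. Since $K_\delta$ is the average of the $c_\delta(v)$, (a) follows.

For (b), minimise the same sum over the balanced placements that pack $P$, and let $b$ be a position with no vertex of $P$. After any flips of $ab$-teams, $P$ is still packed. So $\|\mathbf{c}(a)-\mathbf{c}(b)\| \leq 8\Delta^2$ for every $a$.
\end{proof}

Our next lemma allows a vertex to be moved freely unless its excess is rare.

\begin{lemma}\label{L:move}
Let $\phi$ be a balanced placement with at most $k$ vertices of $P$ at each position, where $k \geq 1$. Suppose that each guest has a vertex of excess $0$ outside $P$, and that $K_\delta \geq 100\Delta^2k$ for each nonzero excess $\delta$ occurring outside $P$. Let $z \notin P$ be a vertex of $H_i$, and let $b$ be a position at which $H_i$ has no vertex of $P$. Then some balanced placement agrees with $\phi$ on $P$ and sends $z$ to $b$.
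\end{lemma}

\begin{proof}
We first show how to interchange two vertices of $H_i$ outside $P$, where one has excess $\delta$ and is at $a$, and the other has excess $0$ and is at $a'$. This is trivial if $\delta=0$. Otherwise apply Lemma~\ref{L:rebalance}(a), keeping these two vertices and $P$ fixed. Now at least $68\Delta^2k$ guests have excess $\delta$ at $a'$. By averaging, there is a position $x \neq a'$ at which more than $2\Delta(2k+1)$ of them have excess $0$. If $x \neq a$, flip every $ax$-team except those, at most $2k+1$, that contain $H_i$ or a guest with a vertex of $P$ at $a$ or $x$. Now some guest $H_j$ has excess $0$ at $a$ and excess $\delta$ at $a'$. Interchange the vertices at $a$ and $a'$ in both $H_i$ and $H_j$.

One such interchange brings a vertex of excess $0$ to $b$, and a second exchanges it with $z$.
\end{proof}

We can now define the exceptional set. A \emph{class} is the set of vertices of one guest with a given nonzero excess. Call $K \geq \Delta^{14}$ a \emph{gap} if no $K_\delta$ lies in $(K,\Delta^{14}K]$. For an integer gap $K$, let $P(K)$ be the set of vertices with a nonzero excess $\delta$ such that $K_\delta \leq K$. For each such $\delta$, take the $K^4$ guests with the most vertices of excess $\delta$, breaking ties by index. (If fewer than $K^4$ guests have such a vertex, take all that do.) Call the guests so obtained \emph{leading}. Let $\cE(K)$ be the union of those classes in $P(K)$ that lie in leading guests and have size at most $K^4$. Then $|\cE(K)| \leq 2\Delta^2K^8 \leq K^9$.

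One of the numbers $\Delta^{14j}$ with $1 \leq j \leq 2\Delta+1$ is a gap. Let $K'$ be the least of these, so that $K' \leq \Delta^{35\Delta}$, and define $\cE=\cE(K')$.

\begin{lemma}\label{L:chain}
Let $K \leq n^{0.1}$ be an integer gap. If some balanced placement packs $\cE(K)$, then some balanced placement packs $P(K)$ and has at most $4\Delta K$ vertices of $P(K)$ at each position.
\end{lemma}

\begin{proof}
Let $P=P(K)$ and $k=4\Delta K$. By Lemma~\ref{L:rebalance}(b), there are balanced placements that pack $\cE(K)$ and have at most $k$ vertices of $P$ at each position. Choose one that minimises $\sum_e\max(0,m_e-\l)$, where $m_e$ is the number of edges within $P$ sent to the pair $e$. Call two positions \emph{far apart} if their distance is at least $3$ in the graph of pairs with $m_e>0$. Each position is far apart from all but at most $2k^2\Delta^2$ positions.

Suppose that $m_e>\l$ for some $e$. One of the edges counted by $m_e$ has an end $z \notin \cE(K)$, say in $H_i$ and at position $a_0$. We will move $z$ and some other vertices of $P$ among pairwise far apart positions, so that vertices arriving at the same position come from different positions. Then every edge within $P$ that moves lands alone on a previously unused pair. The moves will preserve the vectors $\mathbf{c}(v)$, and so this will contradict minimality.

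If the class of $z$ has more than $K^4$ vertices, interchange $z$ with a member of it whose position is far apart from $a_0$. Otherwise $H_i$ is not leading. Suppose we have chosen $a_0,\ldots,a_s$, where $s<\Delta$, and that at $a_s$ the guest $H_i$ has a vertex of $P$, of excess $\delta_s$ and in a class of size $m$. At least $K^4-k$ leading guests have at least $m$ vertices of excess $\delta_s$ and no vertex of $P$ at $a_s$. Their vertices of excess $\delta_s$ occupy at least
\[(K^4/k-1)m>\Delta m+2k^2\Delta^3\]
positions. So one of these guests, $J_s$, has excess $\delta_s$ at a position $a_{s+1}$ that is far apart from $a_0,\ldots,a_s$ and at which $H_i$ has no vertex from a class of size at most $m$. If $H_i$ has a vertex of $P$ at $a_{s+1}$, we continue. The class sizes strictly increase, so for some $r \leq \Delta$ the guest $H_i$ has no vertex of $P$ at $a_r$.

Using Lemma~\ref{L:move}, put a vertex of excess $0$ at $a_r$ in $H_i$, and at $a_s$ in $J_s$ for each $s<r$. We do this one vertex at a time, keeping $P$ and the earlier vertices fixed. This is possible because $K$ is a gap and $\Delta^{14}K \geq 100\Delta^2(k+1)$. Now, for each $s<r$, move the vertex of $H_i$ at $a_s$ to $a_{s+1}$, and interchange the vertices of $J_s$ at $a_s$ and $a_{s+1}$. Also move the vertex of $H_i$ at $a_r$ to $a_0$. These moves are compatible because $J_s \neq J_{s+1}$, and they have the required properties.
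\end{proof}

To \emph{merge} two guests with $\mu_i=0$ is to replace them by their disjoint union, with isolated vertices deleted so that $n$ vertices remain. The new guest is given $\mu_i=0$, so excesses do not change. A decomposition into the merged list yields one into the original list.

\begin{lemma}\label{L:normal}
Suppose some balanced placement packs $\cE$. After some merging of guests, there are a number $K \in [n^{0.05},n^{0.07}]$, a set $P$ of vertices, a map $\psi:P \to V$ that is injective on each guest, a set $D$ of nonzero excesses, and integers $q_\delta(v)$ for $\delta \in D$ and $v \in V$, such that the following hold.
\begin{itemize}[itemsep=0mm]
\item[\textup{(N1)}] There are at most $5\l n$ guests. Each has at least $n/(\Delta+1)$ vertices of excess $0$, and either lies in $P$ or has at most $n/L^B$ vertices in $P$.
\item[\textup{(N2)}] The map $\psi$ packs $P$ and sends at most $K/\Delta$ vertices to each position.
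\item[\textup{(N3)}] Every excess outside $P$ is in $D \cup \{0\}$. If $nk_\delta$ vertices outside $P$ have excess $\delta \in D$, then $k_\delta \geq L^BK$, $\sum_v q_\delta(v)=nk_\delta$ and $q_\delta(v)=k_\delta \pm K$ for all $v$.
\item[\textup{(N4)}] For each $v$, the total excess of $\psi^{-1}(v)$ plus $\sum_i\mu_i+\sum_{\delta \in D}\delta q_\delta(v)$ equals $\l(n-1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $c$ is small, there is an integer $K'' \in [n^{0.05},n^{0.06}]$ such that no $K_\delta$ lies in $(K'',L^{2B+5}K'']$. Apply Lemma~\ref{L:chain} to the gap $K'$. Next use Lemma~\ref{L:move} to move the vertices of $\cE(K'') \setminus P(K')$, one at a time, to distinct positions having no vertex of $\cE(K'') \cap P(K')$, keeping $P(K')$ and the vertices already moved fixed. The resulting placement packs $\cE(K'')$. By Lemmas~\ref{L:chain} and \ref{L:rebalance}(a), some balanced placement packs $P(K'')$, has at most $k=4\Delta K''$ of its vertices at each position, and has $c_\delta(v)=K_\delta \pm 16\Delta^2k$. Let $\psi$ be its restriction to $P(K'')$ and let $D=\{\delta:K_\delta>K''\}$.

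While there are two guests, each with at most $n/4$ non-isolated vertices, whose images under $\psi$ are disjoint, merge them. Suppose $t'$ guests with at most $n/4$ non-isolated vertices remain. Each has at least $(t'-1)/k$ vertices in $P(K'')$, so $t'(t'-1) \leq k^2n$. There are at most $4\l n$ other guests, because each has at least $n/8$ edges.

At most $kL^B$ guests have more than $n/L^B$ vertices in $P(K'')$. Let $P$ consist of $P(K'')$ and all the vertices of these guests. Extend $\psi$ to $P$, injectively on each guest, so as to minimise $\sum_e\max(0,m_e-\l)$ as in the proof of Lemma~\ref{L:chain}. If $m_e>\l$, then an edge on $e$ has an end outside $P(K'')$. We could interchange that end with a vertex of excess $0$ in the same guest at a far apart position. So $\psi$ packs $P$. Finally, let $q_\delta(v)$ be $c_\delta(v)$ minus the number of vertices of excess $\delta$ in $\psi^{-1}(v)$, and let $K=L^{B+4}K''$. Then (N1)--(N4) hold.
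\end{proof}

\section{Approximate decompositions}\label{S:approx}

A \emph{prepared graph} is a graph of maximum degree at most $\Delta$ with the following structure.
\begin{itemize}[itemsep=0mm]
\item Its vertices are partitioned into an independent set of \emph{fixed} vertices and at most $L^4$ \emph{blocks}, each of size at least $n^{0.9}$. Any two vertices of a block are at distance at least $4$.
\item Each block has a \emph{level} in $\{1,\ldots,\Delta+2\}$, and no edge joins two blocks of the same level.
\item Each fixed vertex is given a set of one position, and each block $X$ a set of $|X|$ positions. These \emph{target sets} are disjoint. We write $T(z)$ for the target set of $z$ or of its block.
\end{itemize}
For a family of prepared graphs, define the \emph{load} on a pair $vw$ of positions, and the \emph{mass} at $v$ of a set $Y$ of vertices, by
\[\ell(vw)=\sum_{(y,z)}\frac{\mathbf{1}[v \in T(y),\,w \in T(z)]}{|T(y)||T(z)|} \quad\mbox{and}\quad m(Y,v)=\sum_{z \in Y}\frac{\mathbf{1}[v \in T(z)]}{|T(z)|},\]
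where the first sum is over ordered pairs of adjacent vertices.

\begin{lemma}\label{L:approx}
Let $L^{-B} \leq \eps,\rho \leq \frac12$ and $n^{0.05} \leq K \leq n^{0.07}$. Let $\Gamma$ and $F$ be graphs on $V$, where $F$ has maximum degree at most $K$. Let $G_1,G_2,\ldots$ be at most $n^2$ prepared graphs such that $\ell(e) \leq 1-\eps-\rho\mathbf{1}[e \in \Gamma]$ for every pair $e$. Suppose that any two positions are the targets of fixed vertices with a common neighbour in at most $n^{0.1}$ of the $G_i$. Let $\mathcal{Y}$ be a family of at most $n^2$ sets of non-fixed vertices.

Let $R$ contain each edge of $\Gamma$ independently with probability $\rho$. With probability $1-o(1)$ there is a map $\phi$, injective on each $G_i$ and with $\phi(z) \in T(z)$ for all $z$, that sends the edges to distinct pairs outside $R \cup F$ and satisfies the following for all $Y \in \mathcal{Y}$ and $u,v \in V$.
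\begin{itemize}[itemsep=0mm]
\item[\textup{(i)}] The number of $z \in Y$ with $\phi(z)=v$ is $(1 \pm n^{-0.01})m(Y,v) \pm 2K$.
\item[\textup{(ii)}] If $Y$ has at most one vertex in each $G_i$, and the targets of all fixed neighbours of $Y$ are isolated in $\Gamma$, then at most $3\rho|Y|+K$ vertices $z \in Y$ have $u\phi(z) \in R$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N=\lceil n^{0.4} \rceil$, $Q=n^{0.001}$ and $\eta=n^{-0.1}$.

\textbf{Cells.} Split each block, and independently its target set, uniformly at random into \emph{cells} of size $N$ or $N+1$, with each cell of vertices paired with a cell of positions of the same size. Let $C(z)$ be the cell of positions paired with the cell of $z$, and let $C(z)=T(z)$ for fixed $z$. Let $\ell_i(e)$ be the load due to $G_i$, computed with $C$ in place of $T$. A vertex has at most one neighbour in each block, so $\ell_i(e) \leq 1/N$. The splitting preserves loads and masses in expectation, and two given positions share a cell of $G_i$ with probability $O(n^{-0.5})$. So by Lemma~\ref{L:freedman} we can fix the cells so that, for all pairs $e$ and $e'$,
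\begin{equation}\label{E:cells}
\sum_i\ell_i(e) \leq \ell(e)+\eta \leq 1 \quad\mbox{and}\quad \sum_{i \in I(e,e')}\ell_i(e) \leq n^{-0.3},
\end{equation}
where $i \in I(e,e')$ if two distinct positions in $e \cup e'$ share a cell of $G_i$. We may also assume that each mass $m=m(Y,v)$ changes by at most $L^2\sqrt m+L^4$. Since $N^2=O(n^{0.8})$, a union bound lets us assume that at most $L$ edges join any two cells.

\textbf{The process.} Each pair $e$ has a weight $\xi_e$, which is initially $0$ if $e \in F$ and $1$ otherwise. At each step of the process some pairs are \emph{used}. Let $q_e$ be the probability, given the past, that the step uses $e$. If $e$ is used, its weight becomes $0$. Otherwise its weight is divided by $1-q_e$. There is first one step for each $e \in \Gamma$, which uses $e$ with probability $\rho$. This generates $R$. There is then one step for each $G_i$, which embeds it and uses the images of its edges.

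For disjoint sets $S$ and $J$ of positions, let $\xi(S,J)=\prod_{x \in S,v \in J}\xi_{xv}$. Let $\Pi(z)$ be the set of positions of the fixed neighbours of $z$. We track the following \emph{statistics}. Each term in them belongs to one $G_i$, and its value is frozen just before the step for $G_i$.
\begin{itemize}[itemsep=0mm]
\item[(a)] $|C|^{-1}\sum_{v \in C}\xi(S,v)$, for each cell $C$ of positions and each $S \subseteq V \setminus C$ with $|S| \leq \Delta+2$.
\item[(b)] $|C|^{-1}\sum_{z \in X}\xi(\Pi(z),J)$, for paired cells $X$ and $C$ and each $J \subseteq C$ with $|J| \leq 2$.
\item[(c)] For each pair $vw$, the sum of $\xi(\Pi(y) \setminus \{w\},v)\,\xi(\Pi(z) \setminus \{v\},w)/(|C(y)||C(z)|)$ over all adjacent $y,z$ with $v \in C(y)$ and $w \in C(z)$.
\item[(d)] For $Y \in \mathcal{Y}$ and $v \in V$, the sum of $\xi(\Pi(z),v)/(2M|C(z)|)$ over all $z \in Y$ with $v \in C(z)$, where $M=m(Y,v)+K$.
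\item[(e)] For $z$ and $u$ as in (ii), the sum of $\xi(\Pi(z),v)/|C(z)|$ over all $v \in C(z)$ with $uv \in R$. We start tracking this once $R$ has been generated.
\end{itemize}
Each statistic is a nonnegative combination of products of at most $2\Delta$ weights, with coefficients summing to at most $1$. Some set of at most $\Delta+2$ positions meets every pair involved in it. Let $\beta$ be the largest total coefficient of the terms involving any one pair. Then $\beta \leq 1/N$ in (a), (b) and (e), and $\beta \leq 1/M$ in (d) by \eqref{E:cells}. In (c), the terms involving $xv$ have total coefficient at most $\sum_i\ell_i(xv)/N$ over non-fixed $z$, and at most $n^{0.1}/N$ over fixed $z$. So there $\beta \leq 2n^{-0.3}$.

We stop the process if a step fails, in the sense defined below, or if a statistic moves more than $Q^4\sqrt\beta+n^{-0.2}$ from its starting value. Until then (a) and (b) are $1 \pm \eta$, and (c) is at most $\ell(vw)+2\eta$. We will show inductively that all weights are at most $2/\eps$. As $c$ is small, each product that we consider is then at most $Q$.

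\textbf{Embedding one graph.} The weights do not change while $G_i$ is being embedded. We treat its blocks in order of level, and each block one cell at a time. Let $S(z)$ be the set of positions of the neighbours of $z$ placed so far, including the fixed ones. Let $\eta_j=L^{5j}\eta$, which is at most $n^{-0.09}$ for $j \leq \Delta+2$. We will map each cell $X$ of level $j$ to its partner $C$ by a random bijection such that, given the past,
\begin{equation}\label{E:marginal}
\mathbb{P}(\phi(z)=v)=(1 \pm \eta_j)\,\xi(S(z),v)/|C| \quad\mbox{for all $z \in X$ and $v \in C$.}
\end{equation}
If $J$ is a set of at most two positions in later cells, then \eqref{E:marginal} and (a) give
\begin{equation}\label{E:mean}
\mathbb{E}\,\xi(J,\phi(z))=1 \pm 3\eta_j.
\end{equation}

To obtain \eqref{E:marginal}, fix $J \subseteq C$ with $|J| \leq 2$, and follow $\Sigma=\sum_{z \in X}\xi(S(z),J)$ as the earlier cells are embedded. By (b) it starts at $(1 \pm \eta)|C|$. Each earlier block affects each term at most once. So, by \eqref{E:mean}, the conditional mean changes during that block total at most $3\eta_{j-1}$ times the value of $\Sigma$ at its start. At most $\Delta|C|$ cells affect $\Sigma$, each by at most $LQ$. By Azuma's inequality, with probability at least $1-e^{-L^3}$ the accumulated deviation from the conditional means never exceeds $\eta|C|$. In that case $\Sigma$ stays below $2|C|$, and when we reach $X$ we have
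\begin{equation}\label{E:columns}
\Sigma=(1 \pm 8L^4\eta_{j-1})|C|.
\end{equation}
If \eqref{E:columns} is false for some $J$, the step \emph{fails} and uses no pairs.

Otherwise let $p(z,v)=\xi(S(z),v)/\sum_{v' \in C}\xi(S(z),v')$. By (a) and \eqref{E:columns}, the column sums $s_v=\sum_z p(z,v)$ are $1 \pm \kappa$, where $\kappa=10L^4\eta_{j-1}$. Also $M_{vv'}=\sum_z p(z,v)p(z,v') \geq 1/(2|C|)$ for $v \neq v'$. Since $\sum_v(1-s_v)=0$, the Laplacian system
\[\sum_{v' \in C}M_{vv'}(x_v-x_{v'})=1-s_v \qquad (v \in C)\]
has a solution with $\sum_v x_v=0$. Its equations at the largest and smallest $x_v$ show that every $|x_v| \leq 2\kappa$. The matrix with entries $p(z,v)\bigl(1+x_v-\sum_{v'}p(z,v')x_{v'}\bigr)$ is therefore doubly stochastic. By Birkhoff's theorem it is the mean of a random bijection, and this bijection satisfies \eqref{E:marginal}.

Let $y$ and $z$ be adjacent, with $v \in C(y)$ and $w \in C(z)$. We claim that, over the whole step,
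\begin{equation}\label{E:edge}
\mathbb{P}(\phi(y)=v,\ \phi(z)=w)=(1 \pm n^{-0.05})\,\xi_{vw}\,\frac{\xi(\Pi(y) \setminus \{w\},v)\,\xi(\Pi(z) \setminus \{v\},w)}{|C(y)||C(z)|}.
\end{equation}
At any time let $O$ be the set of unplaced members of $\{y,z\}$. Let $\Lambda=0$ if $y$ has been placed away from $v$ or $z$ away from $w$. Otherwise regard $y$ and $z$ as being at $v$ and $w$. Let $\Lambda$ be $\prod_{o \in O}|C(o)|^{-1}$ times the product of the weights of the images of the edges that meet $O$ and have no unplaced end outside $O$. Then $\Lambda$ starts as the main term in \eqref{E:edge} and ends as the indicator of the event. It is affected by at most $2\Delta$ vertices, and these lie in different cells. By \eqref{E:marginal} and \eqref{E:mean}, placing one of them multiplies its mean by $1 \pm 3n^{-0.09}$. The probability of failure is negligible, because nonzero weights are at least $1$. This proves \eqref{E:edge}. In the same way, for non-fixed $z$,
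\begin{equation}\label{E:vertex}
\mathbb{P}(\phi(z)=w)=(1 \pm n^{-0.05})\,\xi(\Pi(z),w)/|C(z)|.
\end{equation}

No embedding uses a pair of weight $0$. While $\xi_e>0$, each step decreases $1/\xi_e$ by $q_e/\xi_e$. So \eqref{E:edge} and (c) give
\[1/\xi_e \geq 1-\rho\mathbf{1}[e \in \Gamma]-(1+n^{-0.05})(\ell(e)+2\eta) \geq \eps/2,\]
which completes the induction.

\textbf{Tracking the statistics.} For distinct pairs $e$ and $e'$, let $q_{ee'}$ be the conditional probability that a step uses both. By \eqref{E:marginal}, a vertex $z$ goes to any given position with probability at most $2Q/|C(z)|$, whatever happened in earlier cells. So $q_e \leq 4Q^2\ell_i(e)$ in the step for $G_i$. We bound $q_{ee'}$ in that step as follows.
\begin{itemize}[itemsep=0mm]
\item If $i \in I(e,e')$, we use $q_{ee'} \leq q_e$. In the remaining cases we assume $i \notin I(e,e')$.
\item If $e$ and $e'$ are disjoint, then $q_{ee'} \leq 16Q^4\ell_i(e)\ell_i(e')$.
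\item If $e=xv$, $e'=x'v$ and no fixed vertex is at $x'$, then $q_{ee'} \leq 8Q^3\ell_i(e)/N$. The case of $x$ is symmetric.
\item If $e=xv$, $e'=x'v$ and there are fixed vertices at $x$ and $x'$, then $q_{ee'} \leq 2Q/N$, and $q_{ee'}=0$ for all but $n^{0.1}$ values of $i$.
\end{itemize}
By \eqref{E:cells}, the sum of $q_{ee'}+q_eq_{e'}$ over all steps is $O(Q^4n^{-0.3})$.

Consider an unfrozen term involving a set $E$ of pairs. In expectation, a step multiplies it by the probability that no pair in $E$ is used, divided by $\prod_{e \in E}(1-q_e)$. Both of these quantities are within $\sum_{e \neq e' \in E}(q_{ee'}+q_eq_{e'})$ of $1-\sum_{e \in E}q_e$, and the second is at least $\frac12$. So the conditional mean changes of a statistic total at most $n^{-0.2}$ in absolute value.

Given the past, the only random part of a change is the loss of the rescaled terms that involve a used pair. At most $\Delta(\Delta+2)$ relevant pairs are used in a step, so this loss is at most $Q^2\beta$. Its conditional means sum to at most $Q^4$, because the sum of $q_e$ over all steps is at most $5Q^2$. By Lemma~\ref{L:freedman}, the accumulated deviation stays below $Q^4\sqrt\beta$ with probability at least $1-e^{-L^3}$. There are at most $e^{L^2}$ statistics, so with probability $1-o(1)$ the process is never stopped.

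Finally, $2M$ times the starting value of (d) is $m(Y,v) \pm (K+L^2\sqrt M+L^4)$, and (d) moves by at most $n^{-0.02}$. So (i) holds with probability $1-o(1)$, by \eqref{E:vertex} and Lemma~\ref{L:freedman}. With probability $1-o(1)$ each statistic (e) starts below $\frac32\rho$ and so stays below $2\rho$, and (ii) follows in the same way.
\end{proof}

\section{The absorber}\label{S:switch}

In this section $Z=\{1,\ldots,s\}$, where $s$ is large. We identify an integer weighting of the pairs in $Z$ with a quadratic form in variables $t_1,\ldots,t_s$, by letting the pair $ax$ correspond to $t_at_x$. The \emph{degree} of a form $f$ at $a$ is $\partial f/\partial t_a$ evaluated at $(1,\ldots,1)$. A \emph{product} is a form $(t_a-t_b)(t_x-t_y)$ with $a \neq b$ and $x \neq y$. All its degrees are $0$. It is \emph{proper} if $a,b,x,y$ are distinct, in which case it is a $4$-cycle with alternating signs.

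\begin{lemma}\label{L:cycles}
There is a multiset $\mathcal{Q}$ of proper products, with each element of $Z$ in $O(s)$ of them, such that every weighting $f$ of the pairs in $Z$ by integers in $[-\l-1,\l+1]$ with all degrees $0$ is the sum of a sub-multiset of $\mathcal{Q}$.
\end{lemma}

\begin{proof}
We first allow improper products. Since its degrees are $0$, the form $f$ is unchanged when a constant is added to every variable. So it is an integer combination of the products $(t_j-t_{j+1})(t_k-t_{k+1})$ with $j \leq k<s$. Subtract from $f$ one copy of each product whose coefficient is odd. This leaves $2g$, where $g$ is an integer form whose degrees are $0$ and whose coefficients $g_{ax}$ are $O(1)$. Comparing coefficients gives $2g=-\sum_{a<x}g_{ax}(t_a-t_x)^2$. So it suffices to take the products above and $O(1)$ copies of each $\pm(t_a-t_x)^2$.

Write $u'=u+1$ and $u''=u+2$, modulo $s$. For each product $(t_a-t_b)(t_x-t_y)$ taken so far, choose distinct $p,q \in Z$ that differ from $u$, $u'$ and $u''$ for all $u \in \{a,b,x,y\}$. Do this so that each element is chosen $O(s)$ times. Replace the product by the four products $\pm(t_u-t_p)(t_v-t_q)$, with $u \in \{a,b\}$ and $v \in \{x,y\}$, that sum to it. When $u=v$, further replace $(t_u-t_p)(t_u-t_q)$ by the first two terms on the right of the identity
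\[(t_u-t_p)(t_u-t_q)=(t_{u'}-t_p)(t_u-t_q)+(t_u-t_{u'})(t_{u''}-t_q)+(t_u-t_{u'})(t_u-t_{u''}).\]
All products are now proper. In our expression for $f$, the omitted term $(t_u-t_{u'})(t_u-t_{u''})$ has total coefficient equal to the coefficient of $t_u^2$ in $f$, which is $0$.
\end{proof}

A \emph{switch} consists of distinct vertices $a_1,\ldots,a_m$ called \emph{hubs}, a list $x_1,\ldots,x_m$ of other vertices called \emph{terminals}, which may contain repeats, and a nonempty family of \emph{states}. Each state is an edge set $\{a_{\omega(j)}x_j:1 \leq j \leq m\}$ for some permutation $\omega$.

\begin{lemma}\label{L:switches}
Let $R_0$ be a sub-multigraph of $(\l+1)K_Z$. There is a simple graph $\Theta$, on $Z$ and some new vertices and with no edge inside $Z$, and there is a family of switches, such that the following hold.
\begin{itemize}[itemsep=0mm]
\item[\textup{(a)}] Each switch has $O(1)$ vertices and there are $O(s^2)$ switches. Each vertex of $Z$ is in $O(s)$ switches and each new vertex is in $O(1)$.
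\item[\textup{(b)}] The new vertices can be ordered, after $Z$, so that each lies in a common switch with all its earlier neighbours in $\Theta$.
\item[\textup{(c)}] For every sub-multigraph $R'$ of $(\l+1)K_Z$ with the same degrees as $R_0$, one state of each switch can be chosen so that these states decompose $\Theta \cup R'$.
\end{itemize}
\end{lemma}

\begin{proof}
The switches will share \emph{slots}, each of which lies on a pair $ax$ in $Z$ with $a<x$. Each edge of $(\l+1)K_Z$ is a \emph{direct} slot, and a switch \emph{takes} it by including it in its state.

An \emph{indirect} slot shared by $d$ switches has new vertices $y,h_1,\ldots,h_d$ and edges $ay$, $yh_j$ and $h_jx$ for $1 \leq j \leq d$. The $j$th of these switches either \emph{takes} the slot, by including $ay$ and $h_jx$ in its state, or else includes $yh_j$. The slot also has a private switch with hubs $h_1,\ldots,h_d$, whose $j$th state consists of $yh_j$ and the edges $h_kx$ with $k \neq j$. If exactly one switch takes the slot, then the private switch can cover its remaining edges. The graph $\Theta$ will be the union of the indirect slots, and listing each $y$ before its $h_j$ gives (b).

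For each cycle in the multiset $\mathcal{Q}$ of Lemma~\ref{L:cycles}, create an indirect slot on each of its four edges and a \emph{cycle switch} sharing them. The four paths $a,y,h_j,x$ of this switch form a $12$-cycle. One colour class of the $12$-cycle gives the hubs, and its two perfect matchings are the states. So the switch takes either the two \emph{positive} slots or the two \emph{negative} slots.

Call the slots defined so far \emph{outer}. Suppose there are $s_{ax}$ of them on $ax$. Let $k_{ax}$ be the number of positive slots on $ax$ plus the multiplicity of $ax$ in $R_0$. Montgomery \cite{Mon} proved that, for each $m$ at least an absolute constant $m_0$, there is a bipartite graph of absolutely bounded maximum degree with the following property. Its parts are $X$ and $Y \cup Y'$, where $|X|=3m$ and $|Y|=|Y'|=2m$, and for each $m$-subset $Y''$ of $Y'$ it has a perfect matching between $X$ and $Y \cup Y''$.

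Take such a graph with $m=\max(m_0,s_{ax})$. Identify $s_{ax}$ vertices of $Y'$ with the outer slots on $ax$. Create an indirect \emph{inner} slot on $ax$ for each vertex of $Y$ and for $m-k_{ax}$ further vertices of $Y'$, and delete the rest of $Y'$. For each vertex of $X$, create a \emph{selector} switch that shares the adjacent slots and can take any one of them. Its hubs are $a$ and its vertices $h_j$, and its terminals are $x$ and its vertices $y$. Together, the selectors can take all the inner slots and any $k_{ax}$ of the outer slots. Since $\sum_x s_{ax}=O(s)$, (a) holds.

For (c), write $R'-R_0$ as the sum of a sub-multiset $\mathcal{Q}'$ of $\mathcal{Q}$. Let the cycle switches for $\mathcal{Q}'$ take their positive slots, and let the others take their negative slots. On each pair $ax$, the indirect outer slots not yet taken and the edges of $R'$ number exactly $k_{ax}$ together. The selectors take these and the inner slots, and the private switches cover the rest of $\Theta$.
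\end{proof}

The next lemma lets us operate a switch using vertices of any one degree $r \geq 1$.

\begin{lemma}\label{L:grid}
Consider a switch with terminals $x_1,\ldots,x_m$, and let $p>\max(r,m)$ be prime. There are a set $O$ of $rp-1$ further points and $r$-sets $S_{jg}$, for $1 \leq j \leq m$ and $g \in \mathbb{Z}_p$, with the following properties. For each $j$ the sets $S_{jg}$ partition $O \cup \{x_j\}$, for each $g$ they are disjoint, and no two of the sets share two elements.
\end{lemma}

\begin{proof}
Let $O=(\{1,\ldots,r\} \times \mathbb{Z}_p) \setminus \{(r,0)\}$. Let $S_{jg}=\{(k,g+jk):1 \leq k \leq r\}$, with $(r,0)$ replaced by $x_j$ if it occurs. The properties hold because two lines meet in at most one point, and $jk \neq j'k$ in $\mathbb{Z}_p$ for $j \neq j'$.
\end{proof}

To \emph{install} the switch we need, for each $g \in \mathbb{Z}_p$, a guest with vertices $z_{1g},\ldots,z_{mg}$ of degree $r$ at mutual distance at least $4$. We place the neighbours of $z_{jg}$ on $S_{jg}$. For any permutation $\omega$, we may then place every $z_{jg}$ at $a_{\omega(j)}$. The edges at these vertices cover each $a_{\omega(j)}x_j$, and each pair joining a hub to $O$, exactly once. Neither the other edges nor the set of positions used by any guest depends on $\omega$. So the state of an installed switch can be changed without any other effect.

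\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

Let $\gamma=L^{-20}$, and let each term of the sequence
\[\gamma,\ \alpha,\ \zeta,\ \upsilon,\ \sigma,\ \rho,\ \pi,\ \theta,\ \eps,\ L^{-B}\]
after the first be the tenth power of the one before. This defines $B$. Fix sets $U \subseteq Z \subseteq A \subseteq V$ of sizes $\lceil \upsilon n \rceil$, $\lceil \zeta n \rceil$ and $\lceil \alpha n \rceil$, and let $W=V \setminus A$. Split $Z \setminus U$ as evenly as possible into $Z_1,Z_2,Z_3,Z_4$. Let $R$ contain each pair between $U$ and $V \setminus U$ independently with probability $\rho$. We reveal its pairs meeting $A \setminus Z$ in Step 3, those meeting $W$ in Step 5, and the rest in Step 6. Each property that we require of a random choice below holds with probability $1-o(1)$.

Suppose some balanced placement packs $\cE$. Apply Lemma~\ref{L:normal} and place $P$ by $\psi$. Let $F$ be the graph of pairs that receive an edge, which has maximum degree at most $K$. The guests lying in $P$ are finished, and `guest' now refers to the others. Throughout, $\delta$ ranges over $D$. We call the $q_\delta(v)$ \emph{quotas}. By (N4), the degrees at $v$ sum to $\l(n-1)$ once every guest has a vertex at $v$ and exactly $q_\delta(v)$ of those outside $P$ have excess $\delta$, for each $\delta$.

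\medskip\noindent\textbf{Step 1: sites and types.}
Activate each vertex independently with probability $\gamma$. A \emph{site} is an activated vertex with no other activated vertex and no vertex of $P$ within distance $8$. Call a vertex \emph{common} if its excess is $0$ or is some $\delta$ with $k_\delta \geq n/L^4$. At least $n^2/(2\Delta)$ vertices are non-isolated, and at most $3\Delta n^2/L^4$ are not common. So for some $r \geq 1$, at least $n^2/L^2$ vertices have degree $r$, are common, and have only common neighbours. The sites among these are \emph{good}.

Independently give each guest type $0$, $1$, $2$, $3$ or $4$, with probabilities $\gamma$, $\pi$, $\pi$, $\sigma$ and $\sigma$ respectively. Otherwise call it \emph{ordinary}. Guests of types $1$ to $4$ are \emph{special}. \emph{Select} each site of a special guest independently with probability $\sigma$.

A ball of radius $8$ has at most $L^8$ vertices. So a vertex at distance more than $8$ from $P$ is a site with probability $(1 \pm L^{-12})\gamma$, and by (N1)--(N3) the other vertices are negligible in each count below. Azuma's inequality for the activations, and Lemma~\ref{L:freedman} for the types and selections, give the following.
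\begin{itemize}[itemsep=0mm]
\item[(S1)] Each guest has at least $\gamma n/L$ sites of excess $0$ and at most $(1-1/L)\gamma n$ other sites. Each special guest has at most $\sigma n$ selected sites, of which at least $\sigma^2n$ have excess $0$.
\item[(S2)] The ordinary guests have at least $(1-L^{-3})\gamma nk_\delta$ sites of excess $\delta$. The guests of type $0$ have at least $\gamma^3n^2$ good sites.
\item[(S3)] A special type of probability $\tau$ has at most $6\l\tau n$ guests. They have at most $2\tau nk_\delta$ vertices of excess $\delta$, at least $\tau\sigma\gamma^2nk_\delta$ selected sites of excess $\delta$, and at least $\tau\sigma\gamma^2n^2$ selected good sites.
\end{itemize}
We will use each site for at most one purpose.

\medskip\noindent\textbf{Step 2: loose vertices.}
Each special guest will have some \emph{free} positions, to be filled at the end by its \emph{loose} vertices. Positions at which the guest has a vertex of $P$ are never free. Among its other positions, all those in $U$ are free. In a guest of type $1$ or $2$, each one in $A \setminus U$ is also free with probability $\pi$, independently, and so are $\lceil \pi n \rceil$ uniformly random ones in $W$, which we reveal in Step 5.

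We plan to put $f_\delta(v)$ loose vertices of excess $\delta$ at $v$. For $v \notin U$ set $f_\delta(v)=\lceil \theta k_\delta \rceil$. The values on $U$ are defined below. The planned total degree of the loose vertices at $v$ is
\[\varphi(v)=\sum_{i:\ v \text{ is free in } H_i}\mu_i+\sum_\delta \delta f_\delta(v).\]
For $v \notin U$ we have $|\varphi(v)| \leq \pi L^2n$. The average $\bar\varphi$ of $\varphi$ over $W$ is already determined.

There are four kinds of loose structure. Each has a \emph{frame} of at most $L^3$ non-loose vertices, which we place now.
\begin{itemize}[itemsep=0mm]
\item In a guest of type $1$ or $2$, the ball of radius $2$ about each selected site is a \emph{complex} with that site as its \emph{centre}. All its vertices are loose. Its frame is the set of vertices at distance $3$ from the centre, and goes in $Z_1$.
\item In guests of type $3$, some selected good sites are loose and are called \emph{singles}. One neighbour of each single is its \emph{root}. The other neighbours form its frame, and go in $Z_2$.
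\item In a guest of type $4$, each selected site of nonzero excess is loose and is called a \emph{token}. Its frame is its neighbourhood, and goes in $Z_3$.
\item In each special guest, just enough unselected sites of excess $0$ are made loose that there are as many loose vertices as free positions. These are \emph{blanks}. The frame of a blank is its neighbourhood, and goes in $Z_4$.
\end{itemize}
By (S1) the blanks can be chosen, and each special guest has between $|U|/2$ and $2|U|$ of them.

We choose the singles as follows. By (S1) and (S3), at least $\sigma^2n$ guests of type $3$ have at least $\sigma^2n$ selected good sites each. Distribute
\[s_W=\bigl\lfloor |W|(\l\rho|U|+\l\eps n-\bar\varphi) \bigr\rfloor\]
singles as evenly as possible among these guests, and leave their roots unplaced. Each of these guests receives between $n^{0.9}$ and $\sigma^2n/2$. Then, for each $x \in A \setminus Z$, greedily choose
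\[s(x)=\lfloor \l\rho|U|+\l\eps|W|-\varphi(x) \rfloor\]
further singles, in distinct guests with no vertex at $x$. Place their roots at $x$, and count these roots as part of their frames. Only $O(\rho n/\sigma^2)$ of the guests are ever unavailable, so this is possible.

Place the remaining frame vertices one at a time. Call a pair of positions \emph{marked} if it is in $F$ or is occupied by two vertices of one frame. For each vertex we avoid the positions that are occupied or free in its guest, and those that form a marked pair with an earlier vertex of its frame. If it has excess $\delta$, we also avoid the positions that already have $\gamma k_\delta$ frame vertices of excess $\delta$. By (S3), these rules exclude $O(\upsilon L^2n)$, $O(\sigma L^6n)$ and $O(\sigma n/\gamma)$ positions respectively. Each is $o(\zeta n)$, so the procedure succeeds.

Finally, choose the integers $f_\delta(u)$ for $u \in U$, as equal as possible, so that $\sum_{v \in V}f_\delta(v)$ is the number of loose vertices of excess $\delta$. By (S3),
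\begin{equation}\label{E:fU}
\sigma^2k_\delta \leq f_\delta(u) \leq 6\sigma k_\delta/\upsilon \quad\mbox{for all $u \in U$.}
\end{equation}

\medskip\noindent\textbf{Step 3: the edges in $A$.}
Reveal $R$ between $U$ and $A \setminus Z$. Let $\rho_x=\rho$ if $x \in U$, and let $\rho_x=0$ otherwise. For $x \in Z$, let $g(x)$ be the number of edges that join a frame vertex at $x$ to a loose vertex or to a frame vertex in $Z$. Put
\[h(x)=\l\eps|W|+\l\rho_x(n-|Z|)-g(x)-\varphi(x).\]
Then $|h(x)| \leq \upsilon n$. Let $\bar h$ be the average of $h$. Give each pair $xy$ in $Z$ a multiplicity by randomly rounding $\l+(h(x)+h(y)-\bar h)/|Z|$ to an adjacent integer, preserving its mean. This yields a sub-multigraph $R_0$ of $(\l+1)K_Z$ in which each $x$ has degree $\l|Z|+h(x) \pm n^{0.6}$.

Apply Lemma~\ref{L:switches} to $R_0$. Apply Lemma~\ref{L:grid} to each switch, with a prime $p \in [L,2L]$ and with its own set $O$. Let $\Theta^+$ consist of $\Theta$ and, for each switch, all pairs joining a hub to $O$ and all pairs within a set $S_{jg}$. This is a simple graph with $O(|Z|^2L^2)$ vertices outside $Z$, each of degree $O(L^2)$.

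Map these vertices greedily to $A \setminus Z$, first in the order from Lemma~\ref{L:switches}(b) and then the sets $O$. We use each position at most $|Z|$ times and keep the map injective on each switch together with its set $O$. We send the edges of $\Theta^+$ to distinct pairs that are neither marked nor in $R$. The earlier neighbours of a vertex always have distinct positions, and the unavailable pairs form a graph of maximum degree $O(|Z|L^2)$. So only $O(|Z|L^4)=o(|A|)$ positions are ever excluded.

Install every switch at its image, using good sites in guests of type $0$. For now, choose states that decompose $\Theta \cup R_0$. The edges of $R_0$ are provisional and may overlap other edges in $Z$. Next, cover each uncovered edge of $\l K_A$ that is not inside $Z$ and not on a pair of $R$, by placing a good site of a guest of type $0$ and one of its neighbours at its ends.

Each of these tasks needs a guest with $O(1)$ unused good sites and no vertex at $O(L)$ specified positions. Each position is involved in $O(\alpha n)$ tasks. So at most $O(L\alpha n^2)$ sites are ever unavailable, and by (S2) a suitable guest always exists.

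\medskip\noindent\textbf{Step 4: the positions in $A$.}
The roots and the vertices placed in Step 3 are common. So each $x \in A$ has so far received at most $2\gamma k_\delta$ vertices of excess $\delta$ outside $P$. Taking the positions $x \in A$ in turn, we raise this number to exactly $q_\delta(x)-f_\delta(x)$ for every $\delta$, by placing sites of distinct ordinary guests at $x$.

To see that this is possible, let $D' \subseteq D$ be nonempty. By (S2) and (N3), the ordinary guests with no vertex at $x$ still have at least $(1-L^{-2})\gamma n\sum_{\delta \in D'}k_\delta$ unused sites with excess in $D'$. By (S1), these sites lie in at least
\[\frac{1-L^{-2}}{1-L^{-1}}\sum_{\delta \in D'}k_\delta \geq \sum_{\delta \in D'}q_\delta(x)\]
guests. So Hall's theorem applies. Afterwards, in every guest, fill each position of $A$ that is neither occupied nor free with an unused site of excess $0$.

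Call the vertices placed so far \emph{fixed}, and call those that are neither fixed nor loose \emph{bulk} vertices. Exactly $\sum_{w \in W}(q_\delta(w)-f_\delta(w))$ bulk vertices have excess $\delta$.

For $x \in A$, the degrees of the vertices now at $x$ sum to $\l(n-1)-\varphi(x)$ by (N4). We count their edges to non-bulk vertices, with errors $O(n^{0.6})$. If $x \notin Z$, there are $\l|A|-\l\rho|U|+s(x)$. If $x \in Z$, there are $\l(1-\rho_x)|A \setminus Z|+\l|Z|+h(x)+g(x)$. In both cases, the number of edges from vertices at $x$ to bulk vertices is
\begin{equation}\label{E:AW}
\l(1-\eps-\rho_x)|W|+O(n^{0.6}).
\end{equation}
Similarly, the degrees of the bulk vertices sum to $|W|(\l n-\bar\varphi)+O(n^{1.6})$. Exactly $s_W$ edges join bulk vertices to loose ones. Without these edges the sum is
\begin{equation}\label{E:Wdeg}
|W|\bigl(\l(1-\eps)n-\l\rho|U|\bigr)+O(n^{1.6}).
\end{equation}
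Subtracting \eqref{E:AW} for each $x \in A$, the number of ordered pairs of adjacent bulk vertices is
\begin{equation}\label{E:WW}
\l(1-\eps)|W|^2+O(n^{1.6}).
\end{equation}

\medskip\noindent\textbf{Step 5: the bulk vertices.}
Obtain $G_i$ from $H_i$ by deleting the loose vertices and the edges between fixed vertices. The theorem of Hajnal and Szemer\'edi \cite{HSz} says that a graph of maximum degree less than $k$ can be split into $k$ independent sets whose sizes differ by at most $1$. Use it to split the bulk vertices other than roots into $\Delta+1$ independent levels. Use it again, on the third power of $G_i$, to split each level into $\lceil L^3 \rceil$ blocks. The bulk roots, if there are any, form one more block, of level $\Delta+2$.

Independently for each guest, partition its unoccupied positions in $W$ uniformly at random into its free positions in $W$ and the target sets of its blocks. Each $G_i$ is now a prepared graph. Also assign each guest uniformly at random to one of $\l$ \emph{layers}. By \eqref{E:AW}, \eqref{E:WW}, (N1) and (N2), the expected load in a layer is $1-\eps-\rho_x \pm \eps^2$ on each pair $xw$ with $w \in W$, and it is $0$ inside $A$. A guest contributes at most $n^{-0.9}$ to any load, so all loads are within $\eps^2$ of their means.

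Two fixed vertices with a common neighbour in $G_i$ either both lie in $P$ or belong to the same site. In the second case they lie in one frame, on one set $S_{jg}$, or on one edge covered in Step 3. So any two positions carry such vertices in at most $K+O(1)$ guests.

Apply Lemma~\ref{L:approx} to each layer, with $\eps/2$ in place of $\eps$, with $\Gamma$ the set of pairs between $U$ and $W$, and with the same $R$ for all layers. For $\mathcal{Y}$ take the following sets, restricted to the layer:
\begin{itemize}[itemsep=0mm]
\item the bulk vertices of each excess $\delta$;
\item the bulk vertices of each degree in the graphs $G_i$;
\item for each $x \in Z_2$, the set $Y_x$ of bulk roots of singles whose frames use $x$.
\end{itemize}
This places all bulk vertices. Since the target sets were random, (i) shows that each of these sets $Y$ has $(1 \pm \eps^2)|Y|/|W| \pm LK$ vertices at each $w \in W$. Together with \eqref{E:AW}, \eqref{E:Wdeg} and (ii), this gives the following.
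\begin{itemize}[itemsep=0mm]
\item[(B1)] The uncovered edges that meet $W$ and are not on pairs of $R$ form a multigraph $E$ of maximum degree at most $3\l\eps n$.
\item[(B2)] Each $v \notin U$ is short of its quota $q_\delta(v)$ by $(1 \pm \frac12)\theta k_\delta$.
\item[(B3)] For all $x \in Z_2$ and $v \notin Z$, at most $n^{0.1}$ singles have their root at $v$ and a frame vertex at $x$.
\item[(B4)] Let $u \in U$. Among the singles in one guest, or among those with a frame vertex at one position of $Z_2$, only $O(\rho\sigma n)$ have their root at an $R$-neighbour of $u$.
\end{itemize}
For roots in $A$, (B3) holds because no pair was marked twice, and (B4) holds because they were placed before $R$ was revealed. For the bulk roots of one guest, (B4) holds because their target set is independent of $R$.

\medskip\noindent\textbf{Step 6: the complexes.}
Reveal the rest of $R$. Any one or two positions outside $U$ have at least $\rho^2|U|/2$ common $R$-neighbours. By (S3) and the random choice of the free positions, for any two positions there are at least $\pi^4n^2$ complexes with good centres in guests of type $1$ in which both are free. Similarly, for any position there are at least $\pi^3nk_\delta$ complexes with centres of excess $\delta$ in guests of type $2$ in which it is free.

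First, cover each edge $vw$ of $E$ in turn. To do so, take an unused complex with a good centre, in a guest of type $1$ in which $v$ and $w$ are free and unoccupied. Place the centre at $v$ and one of its neighbours at $w$. By (B1), only $O(\eps n^2)$ complexes are ever unavailable. The vertices placed are common, so each position gains $O(\eps L^4k_\delta)$ vertices of excess $\delta$.

Next, take the excesses $\delta$ in increasing order of $k_\delta$. Meet the quota $q_\delta(v)$ at every $v \notin U$ by placing centres of excess $\delta$ from guests of type $2$ in which $v$ is free and unoccupied. By (B2), at most $2\theta nk_\delta$ such centres are used in all. By the choice of order, at most $4\Delta\theta k_\delta$ guests of type $2$ already have a loose vertex at $v$. So only $O(\Delta\theta nk_\delta)$ centres are unavailable. After this, fill every remaining free position outside $U$ with the centre, of excess $0$, of an unused complex. There are enough of these by (S1), because a guest has at most $2\pi n$ free positions outside $U$.

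Finally, place all other vertices of complexes greedily in $U$, beginning with those that have a loose neighbour outside $U$. We require each new edge to go on a pair not used before, and each edge to a loose neighbour outside $U$ to go on a pair of $R$. For a vertex of excess $\delta$, we also avoid positions that already have $\rho^5k_\delta$ loose vertices of that excess.

A vertex has at most two loose neighbours outside $U$, so there are at least $\rho^2|U|/2$ candidate positions. By (S3), used pairs exclude $O(\pi L^2n)$ of them and the rule on excesses excludes $O(\rho^5n)$. While we place the vertices with a loose neighbour outside $U$, the guest occupies only $O(\pi Ln)$ positions of $U$. For the later vertices all of $U$ is available as candidates, and the guest occupies $O(\sigma L^2n)$ positions of it. So the procedure succeeds.

\medskip\noindent\textbf{Step 7: singles, tokens and blanks.}
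Every position outside $U$ is now full and meets its quotas. Let $v \notin Z$. The degrees at $v$ sum to $\l(n-1)$, and the only edges at these vertices that are not yet embedded join roots to singles. The only uncovered edges at $v$ lie on pairs of $R$. Let $X_v$ be the set of singles with roots at $v$, and let $U_v$ be the multiset of other ends of the uncovered edges at $v$. It follows that $|X_v|=|U_v|$. Also $|U_v| \geq \l\rho|U|/2$, because Step 6 used only $O(\pi Ln)$ edges at $v$.

We apply Lemma~\ref{L:match} three times. Two items conflict if their frames share a position of $Z$. Two singles, or two tokens, also conflict if they lie in the same guest. A position $u \in U$ is forbidden for an item if its guest has a vertex of $P$ at $u$, or if $R \cup F$ joins $u$ to a position of its frame in $Z$. The only pairs between $U$ and $Z_2 \cup Z_3 \cup Z_4$ used so far are in $R \cup F$. So these rules ensure that no guest repeats a position and that the new edges in $Z$ go on distinct unused pairs.
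\begin{itemize}
\item \emph{Singles.} The groups are the $X_v$, with multisets $U_v$. For $z \in X_v$ we have $p(z,u) \leq 2/(\rho|U|)$, and $p(z,u)=0$ unless $uv \in R$. So by (B4) the sums in condition (a) are $O(\sigma L/\upsilon)$. Singles are common, and each $u \in U$ receives at most $2\l\rho n$ of them. So by \eqref{E:fU}, each $u$ afterwards has at most $f_\delta(u)/2$ loose vertices of excess $\delta$.
\item \emph{Tokens.} The tokens of excess $\delta$ form a group. Its multiset contains each $u \in U$ as often as is needed to meet $q_\delta(u)$. The sizes agree, because all other vertices of excess $\delta$ are placed and all other quotas are met. Here $p(z,u) \leq 3/|U|$, and each item conflicts with $O(\sigma Ln)$ others, so (a) holds.
\item \emph{Blanks.} The blanks of a guest form a group, whose multiset is the set of its unoccupied positions. Here $p(z,u) \leq 2/|U|$, and again (a) holds.
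\end{itemize}
It remains to check condition (b). The groups and frames were determined before the part of $R$ inside $Z$ was revealed. By (B3) and (S3), a given position of $Z$ lies in the frames of at most a proportion $o(1/K)$ of any group. So by Lemma~\ref{L:freedman}, $R$ forbids a given $u$ for a proportion $O(\rho L)$ of a group, and $F$ does so for a proportion $o(1)$. The same bound $o(1/K)$ holds for the proportion of a group of singles or tokens lying in one guest, and at most $K$ guests have a vertex of $P$ at $u$. For blanks the rule about $P$ is redundant and we omit it.

In the other direction, each position outside $U$ has $R$-degree at most $2\rho|U|$, and any two have at most $2\rho^2|U|$ common $R$-neighbours. So $R$ forbids a proportion $O(\rho L)$ of the multiset for a given item. Also $F$ and $P$ forbid only $\Delta K+n/L^B$ positions for it. Thus (b) holds.

\medskip\noindent\textbf{Step 8: absorption.}
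We now have a placement that meets all the quotas and is therefore balanced. It sends exactly $\l$ edges to each pair not inside $Z$. Apart from the provisional edges of $R_0$, it sends at most $\l$ edges to each pair inside $Z$. Let $R'$ be the part of $\l K_Z$ that these other edges leave uncovered. Since the placement is balanced, $R'$ has the same degrees as $R_0$. By Lemma~\ref{L:switches}(c), we can change the states of the switches so that they decompose $\Theta \cup R'$. The result is a decomposition of $\l K_V$. \qed

\section{Proof of Theorems~\ref{T:alg} and \ref{T:sharp} and Corollary~\ref{C:wilson}}

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{T:alg}}}]
We may assume that $\Delta \geq 2$ and, by exhaustive search on small instances, that $n$ is large. By Theorem~\ref{T:main} and Lemma~\ref{L:rebalance}(b), we must decide whether some balanced placement packs $\cE$ and has $c_\delta(v)=K_\delta \pm 16\Delta^2$ throughout. Only boundedly many vectors $\mathbf{c}(v)$ are then possible. Such a placement divides $V$ into boundedly many \emph{parts}: each position used by $\cE$ is a part by itself, and the other positions are grouped by their vectors. Up to relabelling $V$, there are polynomially many choices for the positions of $\cE$, the sizes of the parts and their vectors. We try each choice that is injective on each guest, packs $\cE$, and gives every position degree sum $\l(n-1)$.

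For such a choice we seek nonnegative integers $x_{i\delta T}$, giving the number of vertices of $H_i$ of excess $\delta$ in the part $T$, where $\delta=0$ is now allowed. For each $i$, they must have the correct sums over $\delta$ and over $T$, and must agree with the positions of $\cE$. We also need $\sum_i x_{i\delta T}=|T|c_\delta(T)$, where $c_0(T)=t-\sum_{\delta \neq 0}c_\delta(T)$. Each guest has boundedly many variables, and the running totals over $i$ take polynomially many values. So dynamic programming decides in polynomial time whether such integers exist.

If they do, then for each $T$ form a bipartite multigraph with $x_{i\delta T}$ edges between $i$ and $\delta$. Split each vertex $\delta$ into $c_\delta(T)$ vertices of degree $|T|$. The result is $|T|$-regular, so by K\"onig's theorem it decomposes into perfect matchings, one for each position in $T$. These specify the excess of each guest at each position, and so give the required placement.
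\end{proof}

\begin{proof}[\textbf{\textup{Proof of Theorem~\ref{T:sharp}}}]
Let $\mathcal{H}$ be a list of graphs, each of order at most $k+1$, with $\binom{k+1}2$ edges in total. Let $n=ks+1$, and add to $\mathcal{H}$ a further $s-1$ copies of $K_{k+1}$ and $\binom s2$ copies of $K_{k,k}$. The added graphs decompose $K_n$ with the edges of one $K_{k+1}$ removed. Conversely, in any decomposition of $K_n$ into the whole list, the members of $\mathcal{H}$ form a graph with $\binom{k+1}2$ edges and all degrees divisible by $k$. This graph must be $K_{k+1}$. So the whole list decomposes $K_n$ if and only if $\mathcal{H}$ decomposes $K_{k+1}$.

For (a), take $k=5$ and let $\mathcal{H}$ consist of $K_{3,3}$ and a $6$-cycle. Placing both on the removed $K_6$ gives a balanced placement, but they do not decompose $K_6$.

For (c), let $G$ be a graph with $k+1$ vertices and $m \geq k+1$ edges. Let $\mathcal{H}$ consist of the complement of $G$, a $(k+1)$-cycle and $m-k-1$ single edges. It decomposes $K_{k+1}$ if and only if $G$ is Hamiltonian. We can take $s$ polynomial in $k$ with $k \leq n^\alpha$. Membership of $\mathsf{NP}$ is clear.

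For (b), let $d$ be large and even, let $t=\lceil e^{d/3} \rceil$, and let $n=dt+1$. Then $d \leq 3\log n$. By McKay's formula \cite{McK}, the number of labelled $d$-regular graphs on $n$ vertices is
\[\frac{(nd)!\,e^{-O(d^2)}}{(nd/2)!\,2^{nd/2}\,(d!)^n}=(en/d)^{nd/2}e^{-O(n\log d)}.\]
Since $n! \leq e^{nd/3+O(n\log d)}$, there are more than $t^{nd/2}$ isomorphism classes. Hence there are more than $t^{\binom n2}$ lists of $t$ such classes. But the edges of $K_n$ have only $t^{\binom n2}$ ordered partitions into $t$ parts.
\end{proof}

\begin{proof}[\textbf{\textup{Proof of Corollary~\ref{C:wilson}}}]
The conditions are clearly necessary. Suppose they hold. Every $\mu_i$ is $0$ and $\cE$ is empty, so it suffices to find a balanced placement. Let $\delta$ range over the positive degrees that occur. By the two conditions, there are integers $c_\delta(v)$ with $\sum_\delta\delta c_\delta(v)=\l(n-1)$ for each $v$ and $\sum_v c_\delta(v)=nK_\delta$ for each $\delta$. Choose them to minimise their sum of squares. If $c_\delta(a)-c_\delta(b)>\Delta^3$, then $c_{\delta'}(b)-c_{\delta'}(a)>\Delta$ for some $\delta'$. Moving $\delta'$ units of $c_\delta$ from $a$ to $b$, and $\delta$ units of $c_{\delta'}$ from $b$ to $a$, would then reduce the sum of squares. So $0 \leq c_\delta(v) \leq 2K_\delta$.

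Take the degrees in increasing order of $K_\delta$, and put $c_\delta(v)$ vertices of degree $\delta$ at each $v$. Suppose one of them shares its position $a$ with another vertex of its guest $H_i$. Interchange it with a vertex of degree $\delta$ whose guest has no vertex at $a$ and whose position has no vertex of $H_i$. Such a vertex exists, because at most $(2\Delta+2)K_\delta n/(10\Delta)<nK_\delta$ vertices are excluded. Repeating this removes all coincidences. Placing the isolated vertices in the remaining positions gives a balanced placement.
\end{proof}

\section{Conclusion}

Theorems~\ref{T:alg} and \ref{T:main} show that, for guests of bounded degree, the obstructions to decomposing a large complete multigraph are either numerical or confined to a bounded set of vertices. This supports the view in \cite{CH} that maximum degree is what governs the difficulty of these problems. For cliques it settles the case of bounded orders, but we have not determined the complexity when the orders are large.

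Two further questions seem natural. First, does Theorem~\ref{T:main} hold for $\Delta \leq c\log n$? Our proof needs $\Delta$ positions to have many common neighbours in a graph whose density is a negative power of $\log n$, and this is where the factor $\log\log n$ is lost. Second, can \textsc{$(\l,\Delta)$-graph decomp} be solved in time $f(\l,\Delta)\,n^{O(1)}$ for some function $f$?

\end{document}
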